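\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}

\begin{document}

\title[Localized Eigenfunctions in Negative Curvature]{Partially Localized Eigenfunctions on Surfaces of Continuous Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\em Abstract:} We show that Quantum Unique Ergodicity fails for negatively curved metrics of class $C^2$. Every compact oriented hyperbolic surface has an arbitrarily $C^2$-small conformal perturbation, smooth away from one closed geodesic, for which a sequence of Laplace eigenfunctions puts nearly half of its mass on that geodesic. These are exact eigenfunctions, and their eigenvalues are simple. For a Baire-generic negatively curved $C^2$ metric, every closed geodesic carries such a scar. The conjecture for smooth metrics remains open.
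\medskip

\section{Introduction}

Rudnick and Sarnak \cite{RS} conjectured that Quantum Unique Ergodicity (QUE) holds on compact manifolds of negative curvature. In its weakest form, this says that the measures $|\psi_j|^2dVol$ attached to normalized Laplace eigenfunctions tend to the uniform measure as the eigenvalue grows. It is known for Hecke eigenfunctions on compact congruence surfaces \cite{Lin}. On a general smooth surface of negative curvature, the limits in phase space have positive entropy \cite{An, AN} and full support \cite{DJ, DJN}; see \cite{Non} for a recent survey. These results leave room for a limit with half of its mass on a closed geodesic.

Such limits do occur for quantized cat maps \cite{FNDB}, inside very large eigenspaces, and degeneracy has been proposed as their cause \cite{Sar}. (For quantum maps in higher dimension, scars can also occur with simple spectrum \cite{Kel}.) Brooks \cite{Br1} tested this on hyperbolic surfaces by letting spaces of quasimodes play the part of eigenspaces, and found partially localized vectors in every sufficiently large space. Quasimodes of logarithmic width can even charge a closed geodesic \cite{Br2, EN}. But they are spread over many eigenvalues, and give no information about any single eigenfunction. The ergodic billiards and surfaces for which QUE is known to fail \cite{Has, LZ} have flat pieces, carrying families of non-hyperbolic periodic orbits.

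We prove that true eigenfunctions can localize in strictly negative curvature, with no degeneracy, when the metric is $C^2$. This is the regularity at which the curvature is a continuous function and the geodesic flow is a $C^1$ Anosov flow.

\begin{Theorem}\label{main}
Let $(M,g_0)$ be a compact oriented hyperbolic surface, and let $\epsilon>0$. There is a $C^2$ metric $g$, conformal to $g_0$ and $\epsilon$-close to it in $C^2$, with curvature in $[-1-\epsilon,-1+\epsilon]$, and a closed geodesic $\gamma$ of $g$, such that:
\begin{enumerate}
\item $g$ is $C^\infty$ outside $\gamma$;
\item there are normalized eigenfunctions $\psi_j$ of $\Delta_g$, with simple eigenvalues tending to infinity, for which every weak-* limit point $\mu$ of $|\psi_j|^2dVol_g$ satisfies $\mu(\gamma)\geq \frac12-\epsilon$.
\end{enumerate}
\end{Theorem}

The weight $\frac12$ is that of the cat map scars, and the largest that the entropy bound of \cite{AN} allows in constant curvature. In the $C^2$ topology this behavior is typical. If the curvature of $g$ has range $[-\kappa_2^2,-\kappa_1^2]$, with $0<\kappa_1\le\kappa_2$, put
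$$\Theta(g)=\frac{\kappa_1}{\kappa_1+\kappa_2}.$$

\begin{Theorem}\label{generic}
Let $M$ be a compact oriented surface of genus at least $2$. The following holds for $g$ in a dense $G_\delta$ subset of the negatively curved $C^2$ metrics on $M$. For every closed geodesic $\gamma$ there are normalized eigenfunctions $\psi_j$, with simple eigenvalues tending to infinity, such that $|\psi_j|^2dVol_g\to\mu$ and $\mu(\gamma)\geq\Theta(g)$.
\end{Theorem}

The method gives no H\"older modulus for the curvature, so it does not decide the conjecture for smooth metrics, or in constant curvature. It does show that the sign and pinching of the curvature are not enough to force QUE. For metrics rougher than $C^2$, waves can be trapped in thin channels of large positive curvature \cite{SS}. No such channel exists here, and every geodesic is uniformly unstable.

Here is the mechanism, at eigenvalue $h^{-2}$. The flow stretches a Gaussian wave packet along the unstable direction. By Poisson summation, an evenly spaced row of about $m$ stretched packets is the same function as a row of about $m$ packets elongated along the {\em stable} direction, and these can be stretched by a further factor $m^2$. We therefore build a finite directed graph of geodesic arcs, send a packet along each edge, and apply Poisson summation at each node. There are three difficulties.

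First, the amplitude of a packet depends on its place in the row, so places must be remembered. We record them in the time that a geodesic spends winding around $\gamma$, which can be read monotonically both from its past and from its future. Second, the rows of geodesics are not evenly spaced. A change of the metric of size $h$, at scale $\sqrt h$, can move them, and it is small in $C^2$ if the work is spread over logarithmic time. Third, the beams would cover the surface, leaving no room to act on one without disturbing the others. We make room by slightly slowing the stretching of each packet, so that fewer beams are needed. The result is a quasimode with error $O(h^N)$, which a last perturbation turns into an eigenfunction.

Several ingredients are borrowed. The refocusing is a form of the Talbot effect, and underlies \cite{FNDB}; Gaussian windows that nearly saturate the fractal uncertainty principle appear in \cite{DJb}. We use Gaussian beams \cite{Ral} in the formalism of \cite{Hag}. Lemma~\ref{control} is a version of Franks' lemma for geodesic flows \cite{CP}, and moving the gaps of a dynamical Cantor set by $C^1$-small perturbations is in the spirit of \cite{Mor}.

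\section{A Network of Geodesics}\label{network}

Until section~\ref{proofs}, $g$ is a fixed {\em smooth} metric with $-\kappa_2^2\le K\le-\kappa_1^2<0$, and $\gamma$ is a primitive oriented closed geodesic. After scaling, the injectivity radius exceeds $10$. We fix a small $\eta>0$, put $B=2+\eta$, and then fix a sufficiently large integer $k\geq 100/\eta$. The integer $m$ tends to infinity, and
$$\sqrt h=m^{-kB-1/2}.$$
We write $a\approx b$ for $a/b=m^{o(1)}$. In expressions $m^C$, the exponent depends only on $g$ and $\gamma$. We take $k$ so large that these factors are at most $h^{-1/100}$.

\subsection{Some Geometry of Negative Curvature}
Write $M=\Gamma\backslash\tilde M$. Along each oriented geodesic, the Jacobi equation $\ddot y+Ky=0$ has positive unstable and stable solutions $J^u,J^s$, with
$$\dot J^u/J^u,\ -\dot J^s/J^s\in[\kappa_1,\kappa_2],\qquad \dot J^uJ^s-J^u\dot J^s=1.$$
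Thus $J^uJ^s\asymp1$. The two logarithmic derivatives are $C^1$ functions on the unit tangent bundle, and the weak stable and unstable foliations are $C^1$ \cite{HP}.

For $p,q\in\tilde M$ let $J(p,q)=1+j(d(p,q))$, where $j$ solves the Jacobi equation along $[p,q]$ with $j(0)=0$, $\dot j(0)=1$. This is symmetric in $p,q$, and comparable to the growth of $J^u$ from $p$ to $q$. Let $\angle_p$ be the visual angle on $\partial\tilde M$, and let ``near'' mean within a distance bounded independently of $m$. We use the following standard consequences of the regularity above and of bounded distortion (see also \cite{PPS}).
\begin{enumerate}
\item[(G1)] If $q$ is near $[p,p']$, then $J(p,p')\asymp J(p,q)J(q,p')$.
\item[(G2)] On the shadow cast from $p$ by a ball of fixed radius about $q$, we have $\angle_p\asymp J(p,q)^{-1}\angle_q$. The shadow contains an $\angle_p$-ball of radius $\gtrsim J(p,q)^{-1}$ about the endpoint of the ray through $q$.
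\item[(G3)] A geodesic passes near $q$ exactly when its endpoints subtend an angle $\gtrsim1$ at $q$. On such geodesics the two endpoints, measured by $\angle_q$, are bi-Lipschitz coordinates.
\end{enumerate}
If $J^u$ grows by $m^t$ along a segment, we call $t$ the {\bf duration} of the segment. Its length lies between $t\log m/\kappa_2$ and $t\log m/\kappa_1$.

\subsection{Letters and Words}
Let $\tilde\gamma$ be a lift of $\gamma$, running from $\xi^-$ to $\xi^+$. Fix $o\in\tilde\gamma$, and let $\alpha$ be the generator of its stabilizer that moves towards $\xi^+$. On one of the two arcs between $\xi^-$ and $\xi^+$, fix a half-open fundamental interval $I$ for $\alpha$. For a large constant $C_0$, and $\Lambda\to\infty$, the {\bf letters} are the elements of
$$\mathcal A=\{\beta\in\Gamma:\ \beta\xi^+\in I,\ \ \beta^{-1}\xi^-\in I,\ \ \Lambda/C_0\le J(o,\beta o)\le C_0\Lambda\}.$$
We define $m=|\mathcal A|$.

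\begin{Lemma}\label{letters}
We have $m\asymp\Lambda$. The points $\beta\xi^+$ and $\alpha\beta\xi^+$, for $\beta\in\mathcal A$, are distinct, and consecutive ones are at $\angle_o$-distance $\asymp1/m$. The same holds for the points $\beta^{-1}\xi^-$ and $\alpha^{-1}\beta^{-1}\xi^-$.
\end{Lemma}

{\em Proof:} By (G3), the geodesic from $\xi^-$ to $\beta\xi^+$ passes near $o$ and near $\beta o$. It does so in this order. Otherwise $\beta o$ is near the backward half of $\tilde\gamma$, so $\beta=\alpha^{-l}\beta_0$ with $l$ large and $\beta_0$ in a fixed finite set. Then $\beta_0\xi^+\in\alpha^lI$, which is impossible.

Let $\beta\in\mathcal A$ and $\beta'\in\mathcal A\cup\alpha\mathcal A$, and suppose that $\angle_o(\beta\xi^+,\beta'\xi^+)\le1/\Lambda$. By (G2) and (G1), $\beta' o$ is near $\beta o$, so $\beta'=\beta\beta_0$ with $\beta_0$ in a fixed finite set. If $\beta_0\xi^+\ne\xi^+$, the angle is $\gtrsim1/\Lambda$ by (G2). Otherwise $\beta_0$ is a power of $\alpha$, and it is trivial because $\beta^{-1}\xi^-$ and $\beta'^{-1}\xi^-$ both lie in $I$. This bounds the gaps from below.

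Given $\xi\in I$, take $q$ on the ray $[o,\xi)$ with $J(o,q)=\Lambda$, and $\beta_1\in\Gamma$ with $\beta_1o$ near $q$. Since $\Gamma$ acts minimally on the circle, finitely many translates $\beta_0I$ cover it. Choose one containing $\beta_1^{-1}\xi^-$, and put $\beta=\beta_1\beta_0$. Then $\beta^{-1}\xi^-\in I$ and $J(o,\beta o)\asymp\Lambda$; this determines $C_0$. The geodesic from $\xi^-$ to $\beta\xi^+$ passes near $q$, and hence near $o$ before that. So $\angle_o(\beta\xi^+,\xi)\lesssim1/\Lambda$, and $\beta\in\mathcal A$ unless $\xi$ is within $O(1/\Lambda)$ of an end of $I$. This bounds the gaps from above. Reversing $\gamma$ and inverting $\beta$ gives the last assertion. $\Box$

\medskip
Let $n^+(\beta)\in\{0,\dots,m-1\}$ be the rank of $\beta\xi^+$ in $I$, counted towards $\xi^+$. Let $n^-(\beta)$ be the rank of $\beta^{-1}\xi^-$, counted towards $\xi^-$. Choose $S>0$ with $J(o,\alpha^So)\asymp m^{1+\eta}$, and put $R=(\log m)^{2/3}$. A {\bf word} is an expression
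$$w=\beta_1\alpha^{S+i_1}\beta_2\cdots\alpha^{S+i_{l-1}}\beta_l$$
whose {\bf digits}
\begin{equation}\label{digit}
a_p=m\,i_p+n^-(\beta_p)+n^+(\beta_{p+1})
\end{equation}
satisfy $|a_p|\le Rm$. The powers of $\alpha$ are its {\bf blocks}. Note that $|i_p|\le R+2$, and $e^{O(R)}\approx1$. Let $c_w$ be the geodesic from $\xi^-$ to $w\xi^+$.

The point of (\ref{digit}) is its symmetry. A word has exactly one extension to the right with a given new digit, and exactly one to the left. On either side, the endpoints of the extensions are ordered by that digit.

\begin{Lemma}\label{words}
Consider words with at most $2k$ letters.
\begin{enumerate}
\item[(a)] The geodesic $c_w$ passes, in order, near $o$, $\beta_1o$, $\beta_1\alpha^{S+i_1}o,\dots,wo$. Each letter has duration $1+o(1)$. Each block has duration $1+\eta+o(1)$, during which $c_w$ follows a lift of $\gamma$ in the positive direction.
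\item[(b)] Suppose two words agree from a point $q$ up to the end of some letter, a duration $t$ later, and have next digits $a\neq a'$. Then their forward endpoints subtend at $q$ an angle $\approx m^{-t-B}|a-a'|$, and are ordered monotonically by the digit. If instead one word stops at that letter, the angle is at most $m^{1-t-B+o(1)}$.
\end{enumerate}
Part (b) also holds with the direction reversed.
\end{Lemma}

{\em Proof:} By (G2), a block contracts a neighborhood of $\bar I$ towards $\xi^+$ by a factor $\approx m^{-1-\eta}$, and a letter contracts a fixed neighborhood of $\xi^+$ by a factor $\asymp1/m$. Argue by induction from the right. A final segment of $w$ beginning with a block moves $\xi^+$ by at most $m^{-1-\eta+o(1)}$. One beginning with a letter $\beta$ sends it to within $m^{-B+o(1)}$ of $\beta\xi^+$. The symmetric statements hold for inverses of initial segments. So the ends of $c_w$ subtend an angle $\gtrsim1$ at each of the listed points, and the forward end lies in the shadow of the next point. Now (G3) and (G1) give (a).

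By Lemma~\ref{letters} and (G2), the points $\alpha^{S+i}\beta\xi^+$ with $|i|\le R+2$ are ordered by $mi+n^+(\beta)$. Their gaps are $\approx m^{-B}$, and they lie within $m^{1-B+o(1)}$ of $\xi^+$. Later digits move them by much less than a gap. Transporting these angles to $q$ by (G2) gives (b). $\Box$

\subsection{The Tubes}
A {\bf node} is a word with $2k-1$ letters, and an {\bf edge} is a word with $2k$ letters. An edge runs from the node formed by its first $2k-1$ letters to the node formed by its last $2k-1$ letters. Put $T=(k-1)B+\frac12$, so that $\sqrt h=m^{-T-B}$. The {\bf center} of $c_w$ is the point at duration $T$ (for a node) or $T+B/2$ (for an edge) after the point closest to $o$. Up to duration $o(1)$, this is the middle of the central letter, or of the central block.

Let $t$ be the signed duration from the center. To each node and edge we attach an arc of its geodesic, an inner part of that arc, and a tube of radius $\rho=\sqrt h\,r$ around the arc:
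$$\begin{array}{l|ccc}
 & \text{arc} & \text{inner part} & r\\ \hline
\text{node} & |t|\le\frac12+\frac{3\eta}8 & |t|\le\frac12+\frac\eta4 & m^{1+|t|+\eta/20}\\[3pt]
\text{edge} & |t|\le\frac12+\frac\eta5 & |t|\le\frac12 & m^{|t|+\eta/20}
\end{array}$$
The centers of an edge and of its nodes are $B/2+o(1)$ apart. So their ranges of time overlap, but neither range reaches the inner part of the other. We consider these tubes together with all their $\Gamma$-translates.

\begin{Lemma}\label{isolation}
Let $\sigma$ be a segment of length $1$ in an inner part, with tube radius $\asymp\rho$. For each other tube, cover the points of $\sigma$ whose cross-section meets that tube by an interval. These intervals can be chosen to have length at least $\rho$ each, when nonempty, and total length at most $m^{-\eta/3}$.
\end{Lemma}

{\em Proof:} Let $c$ be the geodesic containing $\sigma$, and fix $q\in\sigma$. Suppose another tube, with axis $c'$ and radius $\rho'$, meets ours over $\sigma$. Let $\theta$ be the sum of the angles at $q$ between corresponding endpoints of $c$ and $c'$, minimized over the two orientations of $c'$. By (G3), the two geodesics are everywhere along $\sigma$ separated by $\gtrsim\theta$ in position or direction. By convexity of the distance, an interval of length $O((\rho+\rho')/\theta)$ suffices.

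There are $m^{2k+o(1)}$ unit segments in all the arcs, and all radii are at most $m^2\sqrt h$. So the tubes with $\theta\ge m^{-20}$ contribute at most $m^{22-k\eta}$.

If $\theta<m^{-20}$, then $c$ and $c'$ stay near each other for duration $19$ on both sides of $q$. Blocks last longer than letters. Hence, within duration $10$ of $q$, each block of either geodesic overlaps a block of the other for duration at least $\eta/3$. Distinct lifts of $\gamma$ cannot stay near each other for so long. Thus $c$ and $c'$ follow the same lifts, in the same direction. Two consecutive lifts determine a double coset $\langle\alpha\rangle\beta\langle\alpha\rangle$, and by the definition of $\mathcal A$ they determine the letter between them and its position. Comparing times with the table, we see that the two words are both nodes or both edges, and that they are aligned and agree around their centers.

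Moving out from the center, suppose they first differ at the $p$-th digit from the right end and at the $p'$-th digit from the left end. Here $0$ means that there is no difference on that side, and $(p,p')\ne(0,0)$. Put $e=0$ for nodes and $e=B/2$ for edges. By Lemma~\ref{words}, if $p\geq1$ then
$$\theta\ge\sqrt h\,m^{pB+t-e-o(1)}|a-a'|,$$
and similarly on the left, with $p'$ and $-t$. Use the side with the larger index, or, if $p=p'$, the side giving $+|t|$. There are $m^{p+p'-1+o(1)}$ words for each value of $a'$, and $\sum_{a'}|a-a'|^{-1}\approx1$. Therefore
$$\sum\frac{\sqrt h}{\theta}\le m^{o(1)}\big(m^{e-1-\eta-|t|}+m^{e-2-\eta+|t|}\big),$$
the two terms coming from $p=p'$ and $p\neq p'$. Here $\rho'\approx\rho$. Multiplying by $r$ gives at most $m^{-\eta/2+\eta/20+o(1)}$ on both kinds of inner part. $\Box$

\medskip
Consequently there is a cutoff $0\le\chi_\sigma\le1$, compactly supported in $\sigma$ and vanishing within distance $\rho$ of all these intervals, with
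\begin{equation}\label{cutoff}
\int_\sigma(1-\chi_\sigma)=o(1),\qquad |\chi_\sigma^{(j)}|\lesssim_j\rho^{-j}\le h^{-j/2}.
\end{equation}
A perturbation supported in the tube over $\operatorname{supp}\chi_\sigma$ is not seen by any other tube.

\section{Construction of the Quasimode}\label{construction}

In dimension $2$, the eigenvalue equation for the metric $(1+V)g$, at eigenvalue $h^{-2}$, is $(h^2\Delta_g+1+V)u=0$. This section proves the following.

\begin{Proposition}\label{quasimode}
Fix $N$. For large $m$ there is a smooth real $V$, supported within distance $o(1)$ of $\gamma$, with
$$\|V\|_\infty=o(1),\qquad\|V\|_{C^2}\le C(g,\gamma)\,\eta,\qquad \|V\|_{C^j}\lesssim_j h^{-j},$$
and a smooth $u$ with $\|u\|_2\ge1$ and $\|(h^2\Delta_g+1+V)u\|_2\le h^N$. For every fixed neighborhood $U$ of $\gamma$,
$$\int_U|u|^2\ge(\Theta(g)-o(1))\|u\|_2^2.$$
\end{Proposition}

We call an error {\bf negligible} if it can be made smaller than any prescribed power of $h$ by carrying our expansions far enough. The number of terms never depends on $m$, and all estimates are uniform over nodes and edges.

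\subsection{Wave Packets}
For a node $v$, take Fermi coordinates $(s,z)$ along $c_v$, with $s=0$ at the center. Then $g=f^2ds^2+dz^2$, where $f=1-\frac12K(s)z^2+O(z^3)$. We use this chart for $|t|\le B$, and normalize $J^u=m^t$. Set
$$y=z/\sqrt h,\qquad V=-2hW,\qquad u=h^{-1/4}e^{is/h}\psi(s,y).$$
The equation becomes $(\mathcal L+\mathcal R)\psi=0$, where
\begin{align}
\mathcal L&=i\partial_s+\tfrac12\partial_y^2-\tfrac12K(s)y^2-W,\nonumber\\
2\mathcal R&=\frac{1-f^{-2}+Kz^2}{h}+2i(f^{-2}-1)\partial_s+\frac h{f^2}\partial_s^2-\frac{f_s}{f^3}(h\partial_s+i)+\sqrt h\,\frac{f_z}f\partial_y.\label{R}
\end{align}

Suppose that $W$ is a real quadratic $W_0=\frac12Q(s)(y-y_0)^2-F(s)(y-y_0)+E(s)$, and that
$$\ddot y_0+Ky_0=F,\qquad \ddot Z+(K+Q)Z=0,\qquad \operatorname{Im}(\dot Z\bar Z)=1.$$
Then $\mathcal L\phi_d=0$ for the orthonormal functions \cite{Hag}
\begin{align*}
\phi_0&=\pi^{-1/4}Z^{-1/2}\exp i\Big(\frac{\dot Z}{2Z}(y-y_0)^2+\dot y_0(y-y_0)+A(s)\Big),\\
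\phi_d&=e^{-id\arg Z}H_d(Y)\,\phi_0,\qquad Y=(y-y_0)/|Z|.
\end{align*}
Here $A$ is the classical action, and the $H_d$ are the normalized Hermite polynomials. Note that $\frac d{ds}\arg Z=|Z|^{-2}$. We call $\phi_0$ a {\bf packet}, with center $y_0$ and width $|Z|$. It has {\bf shape} $b>0$ if $Z=b^{-1}J^s+ibJ^u$. Put $\omega_a=e^{-\pi a^2/m^2}$.

\begin{Lemma}\label{poisson}
For $W=0$ there are packets $\phi^+_a$, with centers $(1-m^{-4})aJ^u$ and a common shape $\asymp1/m$, and packets $\phi_a^-$, with centers $2\pi aJ^s$ and a common shape $\asymp m$, such that
$$\sum_{a\in\mathbb Z}\omega_a\phi_a^-=\sum_{a\in\mathbb Z}\omega_a\phi_a^+.$$
This function has squared norm $(1+o(1))\sum\omega_a^2$ in $L^2(dy)$.
\end{Lemma}

{\em Proof:} Let $\delta=m^{-2}$ and $\delta'=\delta/(1-\delta^2)$. Poisson summation and completing the square give
$$\sum_a\omega_a\,e^{-\pi\delta'X^2-2\pi iaX}=\sum_a\omega_a\,\delta^{-1/2}e^{-\pi\delta'(X-(1-\delta^2)a)^2/\delta^2}.$$
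All the Gaussians here have the same $L^2$ norm, and those on the right are almost orthogonal. If a Jacobi field is written $XJ^u+X'J^s$, then $X$ and $-X'$ are canonically conjugate. Apply the metaplectic operator that changes these coordinates to $(y,\dot y)$. $\Box$

\medskip
The terms with $|a|>Rm$ are negligible, since $e^{-R^2}$ is smaller than every power of $1/m$.

\subsection{Steering the Packets}

\begin{Lemma}\label{control}
Let $\sigma$ be a unit interval with a cutoff satisfying (\ref{cutoff}).
\begin{enumerate}
\item[(a)] There is $F_\sigma\in\chi_\sigma\cdot\operatorname{span}(J^u,J^s)$, with $|F_\sigma|\lesssim J^u$, such that the solution of $\ddot y+Ky=F_\sigma$ vanishing before $\sigma$ equals $J^u$ after $\sigma$.
\item[(b)] For small $\nu$ there is $Q\in\chi_\sigma\cdot\operatorname{span}((J^u)^2,J^uJ^s,(J^s)^2)$, with $|Q|\lesssim|\nu|$, such that $\ddot Z+(K+Q)Z=0$ carries $J^u$ to $e^{-\nu}J^u$ and $J^s$ to $e^{\nu}J^s$ across $\sigma$.
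\end{enumerate}
\end{Lemma}

{\em Proof:} Rescale $J^u$ and $J^s$ to be $\asymp1$ on $\sigma$. Their ratio has derivative $\asymp1$. So in both cases the spanning functions have a uniformly invertible Gram matrix for $ds$, and hence for $\chi_\sigma ds$. By variation of constants, (a) asks that $\int F_\sigma J^s=1$ and $\int F_\sigma J^u=0$. In (b), the derivative at $Q=0$ of the transfer matrix in $SL(2,\mathbb R)$ is given by the integrals of $Q$ against the three products. The inverse function theorem applies, with uniform constants. $\Box$

\medskip
We now define $W$. Each piece will contain a factor $\chi_\sigma$, and will be cut off at distance $r/10$ from the axis of its tube. For such a piece,
\begin{equation}\label{C2}
|\partial_s^i\partial_y^jW|\le\varepsilon\, r^{2-j}\rho^{-i}\quad(i+j\le2)\qquad\Longrightarrow\qquad\|V\|_{C^2}\lesssim\varepsilon.
\end{equation}
By Lemma~\ref{isolation}, the pieces and their $\Gamma$-translates have disjoint supports, so their $C^2$ norms do not accumulate.

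\medskip
{\em Moving a row.} Let $w$ be the edge leaving $v$ with last digit $a$. Since $c_w$ and $c_v$ have the same backward endpoint, $c_w$ is given in the chart of $v$ by
\begin{equation}\label{edge position}
y=X_aJ^u+O(\sqrt h\,m^C)
\end{equation}
in the $C^1$ sense. By Lemma~\ref{words} and our choice of $h$, the numbers $X_a$ are monotone in $a$, with
$$|X_{a+1}-X_a|\approx1,\qquad |X_a|\le m^{1+o(1)}.$$
Assign to $w$ the packet $\phi^+_{\pm a}$, choosing one sign for the whole row so that $X_a^0=\pm(1-m^{-4})a$ is ordered in the same way as $X_a$. Its coefficient is $\omega_a$ for either sign.

Take consecutive unit segments $\sigma_1,\dots,\sigma_n$ in $\frac12+\frac\eta8\le t\le\frac12+\frac\eta4$, with $n\asymp\eta\log m$. Interpolate from $X^0_a$ to $X^n_a=X_a$, letting $X_0^j$ vary linearly with $j$ and each gap $X^j_{a+1}-X^j_a$ vary geometrically. At each step, each gap changes by a factor $1+o(1)$. On $\sigma_j$, apply to the packet with digit $a$ the force
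$$F_a=(X_a^j-X_a^{j-1})F_{\sigma_j}.$$
Its center $y_a$ moves from $X_a^{j-1}J^u$ to $X_a^jJ^u$, and throughout the motion
$$|y_{a+1}-y_a|\approx m^t,\qquad F_{a+1}-F_a=o(|y_{a+1}-y_a|),\qquad |F_a|+|y_a|\le m^{1+t+o(1)}.$$
Let $-\partial_yW$ equal $F_a$ around $y_a$, and pass from $F_a$ to $F_{a+1}$ by a fixed smooth step across the middle third of the gap. Keep it constant beyond the ends of the row, normalize $W(s,0)=0$, and cut off. The displayed bounds give (\ref{C2}) with $\varepsilon=o(1)$. The packets have width $\asymp m^{1-t}$, which is at most $m^{-\eta/4+o(1)}$ times the gaps. So each of them sees an affine potential, and keeps its shape.

Do the same in reversed time for the edges entering $v$, using $\phi_a^-$ and $J^s$.

\medskip
{\em Reshaping a packet.} Let $w$ run from $v$ to $v'$. It now has a forward packet coming from $v$, and a backward packet coming from $v'$. By (\ref{edge position}), both are centered on $c_w$ up to $O(\sqrt h\,m^C)$. The forward one has shape $\asymp m^{-1}$. The center of $v'$ is a duration $B+o(1)$ later, so in the normalization of $v$ the backward one has shape $\approx m^{1-B}=m^{-1-\eta}$.

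Put $t'=t-B/2$, and fix a unit interval $\sigma_*$ containing a point $s_*$ with $t'=2/5$. Apply Lemma~\ref{control}(b) on the unit segments in $|t'|\le\frac14$, with the potential centered at the forward packet. Take $\nu$ proportional to the duration of each segment, and choose the total so that the two packets have the same value of $bJ^u$ at $s_*$. The total is $(\eta+o(1))\log m$, so $|Q|\lesssim\eta$, and (\ref{C2}) holds with $\varepsilon\lesssim\eta$.

During this stage $bJ^u\approx m^{(1-2\eta)t'}$. Hence both packets have width at most $m^{|t'|+o(1)}$ along the edge arc, up to and including $\sigma_*$, and stay well inside its tube. The cutoffs $\chi_\sigma$ of the edge may be used in the chart of $v$, because the cross-sections of the two charts differ by $O(hm^C)=o(\rho)$.

Finally, choose one of these unit segments, $\sigma_0$, on which $|Z|\asymp1$. We allow a further potential $E_w\chi_{\sigma_0}(s)$, with $E_w=O(1)$. It multiplies the packet by any desired constant phase, and satisfies (\ref{C2}) with $\varepsilon\lesssim m^{-\eta/10}$.

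\subsection{Beams and their Matching}
Fix an edge, and the functions $\phi_d$ belonging to its forward packet. In the region $|Y|\le3\log(1/h)$, the potential defined so far is a quadratic $W_0$. We cut off all our functions between $|Y|=\log(1/h)$ and $2\log(1/h)$, and replace the coefficients in (\ref{R}) by Taylor polynomials in $z$. Both errors are negligible.

Let $\mathcal P(\mu)$ denote the sums $\sum p_d(s)\phi_d$ with boundedly many terms and $|p_d^{(j)}|\lesssim_j\mu h^{-j/2}$. Let $\mathcal P^1(\mu)$ denote those for which the $\dot p_d$ obey the same bounds. The operators $y$ and $\partial_y$ act on the $\phi_d$ by raising and lowering, and cost a factor $m^C$. On $\mathcal P^1(\mu)$, the operator $\partial_s$ costs $m^C$, and $\partial_s^2$ costs $h^{-1/2}m^C$. We invert $\mathcal L$ by integrating the coefficients. Thus
\begin{equation}\label{gain}
\mathcal R:\mathcal P^1(\mu)\to\mathcal P(\sqrt h\,m^C\mu),\qquad \mathcal L^{-1}:\mathcal P(\mu)\to\mathcal P^1(\mu\log m).
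\end{equation}
A truncated Neumann series in $\mathcal L^{-1}\mathcal R$ therefore solves $(\mathcal L+\mathcal R)\psi=0$, up to a negligible error, with given data at one value of $s$. Iterating (\ref{gain}) also gives uniqueness: two such solutions in $\mathcal P^1(1)$ whose data differ by $O(\mu)$ differ by an element of $\mathcal P^1(\mu)$, up to a negligible error.

By Green's formula the {\bf flux}
$$h\operatorname{Im}\int\bar u\,\partial_su\,\frac{dz}f=\int\big(|\psi|^2+h\operatorname{Im}\bar\psi\,\partial_s\psi\big)\frac{dy}f$$
of such a solution is independent of the cross-section and of the chart, up to a negligible error. Near $s=0$ we have $W=0$, and the Neumann series is one linear operator on the data $\varphi=\psi(0)$, the same for all edges at $v$. Its $s$-derivative at $0$ is a differential operator in $y$ with polynomial coefficients. So the flux is $\langle(1+\mathcal B)\varphi,\varphi\rangle$, where $\mathcal B$ is a symmetric operator of the same kind, gaining $\sqrt h\,m^C$ on finite sums of the $\phi_d(0)$.

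The {\bf forward beam} of the edge is the solution with data $(1+\mathcal B)^{-1/2}\phi_0(0)$, the square root being a truncated binomial series. It lies in $\phi_0+\mathcal P^1(h^{2/5})$ and has flux $1$, up to a negligible error. The {\bf backward beam} is defined in the same way from $v'$. By linearity, the identity of Lemma~\ref{poisson} holds for the beams at each node on $|s|\le1$, with a negligible error.

\begin{Lemma}\label{matching}
We can choose $E_w$, and a further real potential over $\sigma_0$ contributing $o(1)$ to $\|V\|_{C^2}$, so that the forward and backward beams of $w$ agree over $\sigma_*$ up to a negligible error.
\end{Lemma}

{\em Proof:} Over $\sigma_*$, the appropriate lift of $c_{v'}$ is $z=\sqrt h\,\zeta(s)+O(hm^C)$, for a Jacobi field $\zeta=O(m^C)$. Fermi coordinates depend smoothly on the geodesic. Expanding $|\nabla z'|=1$, $\nabla s'\perp\nabla z'$ and $|\nabla s'|=1/f'$ for the chart $(s',z')$ of $v'$, we find
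$$y'=y-\zeta+O(\sqrt h\,m^C),\qquad \frac{s'-s}h=\text{const}+\dot\zeta y-\tfrac12\zeta\dot\zeta+O(\sqrt h\,m^C).$$
The remainders have full Taylor expansions in $y$, and the same bounds hold for their $s$-derivatives. The main terms form the Weyl translation by $\zeta$, which takes packets to packets.

The centers and shapes of our two packets were matched above, and the stable and unstable slopes are Lipschitz. So after translation their data $y_0,\dot y_0,Z,\dot Z$ agree up to $O(\sqrt h\,m^C)$. Up to negligible terms, the logarithm of their ratio is an imaginary constant plus a polynomial in $Y$ with coefficients $O(\sqrt h\,m^C)$. Choose $E_w$ to remove the constant, and expand the exponential. Then both beams, in the chart of $v$, lie in $\phi_0+\mathcal P^1(h^{1/3})$ over $\sigma_*$.

Suppose that at $s_*$ the backward beam minus the forward beam is $\sum e_d\phi_d$, with $e_d=O(\mu)$ and $\mu\le h^{1/3}$. Equality of the fluxes gives $\operatorname{Re}e_0=O(h^{1/4}\mu)$, up to a negligible error. Add to $W$ the real potential
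$$W_1=\chi_{\sigma_0}(s)\sum_d q_d(s)H_d(Y),$$
cut off between $|Y|=2\log(1/h)$ and $3\log(1/h)$. We treat it, and all earlier corrections of this kind, as part of $\mathcal R$; the Neumann series still gains $h^{1/4}$ at each step. If $q_d=O(\mu)$, the $d$-th coefficient of the forward beam at $s_*$ changes by
$$-i\int\chi_{\sigma_0}\,q_d\,e^{id\arg Z}\,ds+O(h^{1/4}\mu).$$
On $\sigma_0$ the derivative of $\arg Z$ is $\asymp1$. So for $d\ge1$, a real combination $q_d$ of $\cos(d\arg Z)$ and $\sin(d\arg Z)$, of size $O(\mu)$, makes the main term equal to $e_d$. A constant $q_0$ supplies $i\operatorname{Im}e_0$.

This replaces $\mu$ by $h^{1/4}\mu$, and leaves both fluxes and the backward beam unchanged. After boundedly many steps the difference is negligible at $s_*$, and hence over $\sigma_*$. By (\ref{cutoff}), the corrections add $h^{1/3}(\log m)^{O(1)}$ to $\|V\|_{C^2}$. $\Box$

\medskip
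{\em Proof of Proposition~\ref{quasimode}:} All pieces of $V$ lie over central blocks, at duration at least $\eta/9$ from their ends. There the geodesics are within $o(1)$ of $\gamma$. The $C^2$ bound was checked piece by piece, and the other bounds on $V$ follow from (\ref{cutoff}).

For each edge, join its two beams by a partition of unity over $\sigma_*$. At each node, multiply the outgoing beams by a smooth step $\vartheta(s)$, rising from $0$ to $1$ on $[-1,1]$, and the incoming beams by $1-\vartheta(s)$. Let $u_w$ be the result, projected to $M$. Let $\omega_w$ be the product of the $\omega_a$ over the digits of $w$, and set
$$u=\sum_{\text{edges }w}\omega_wu_w,\qquad\Omega=\sum_{\text{edges }w}\omega_w^2\geq1.$$
An edge entering or leaving $v$ with new digit $a$ has weight $\omega_v\omega_a$. So by Lemma~\ref{poisson} the errors caused by $\vartheta$ cancel. Each beam stays in the tubes of its edge and its two nodes, and so meets only the potentials intended for it. There are fewer than $h^{-1}$ edges. Hence $(h^2\Delta_g+1+V)u$ is negligible.

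The inner part of an edge lies in $U$, and has length at least $\log m/\kappa_2$. By Lemma~\ref{isolation}, a proportion $1-o(1)$ of its cross-sections meet no other tube. Each of these carries mass $(1+o(1))\omega_w^2$. Thus
$$\int_U|u|^2\ge(1-o(1))\,\Omega\log m/\kappa_2.$$

Outside $U$, only the parts $|t|\le\frac12+o(1)$ of the node tubes contribute, and these have length at most $(1+o(1))\log m/\kappa_1$. By Lemma~\ref{poisson}, the beams at $v$ together have mass $(1+o(1))\omega_v^2\sum_a\omega_a^2$ on each cross-section. Bound each cross term between two tubes by $2|u'u''|\le|u'|^2+|u''|^2$ on their intersection. By Lemma~\ref{isolation}, these terms sum to $o(1)$ times the diagonal terms. So
$$\int_{M\setminus U}|u|^2\le(1+o(1))\,\Omega\log m/\kappa_1,$$
and the two estimates give the proportion $\Theta(g)$. $\Box$

\section{From Quasimodes to Eigenfunctions}\label{exact}

We have no lower bound on the spacing of the eigenvalues, so even a very accurate quasimode need not be close to an eigenfunction. The next lemma gets around this.

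\begin{Lemma}\label{eigenfunction}
For each $n$ there is $N$ with the following property. Let $\frac12\le\varrho\le2$ satisfy $\|\varrho\|_{C^j}\lesssim_jh^{-j}$, and put $H=-\varrho^{-1}\Delta_g$ and $\lambda=h^{-2}$. Let $u$ be a real unit vector with $\|(H-\lambda)u\|_2\le h^N$. If $h$ is small, there is a smooth $\varrho'$, with $\|\varrho'-\varrho\|_{C^n}\le h$, such that the metric $\varrho'g$ has an eigenfunction within $h$ of $u$ in $L^2$, with a simple eigenvalue in $[\lambda-1,\lambda]$.
\end{Lemma}

{\em Proof:} We work in $L^2(\varrho\,dVol_g)$. The exponents $A_i$ below do not depend on $N$. Let $\delta=h^{N/2}$. There are $O(h^{-2})$ eigenvalues below $2\lambda$, so we can choose $\tau\in[\delta,2\delta]$ with $\lambda'=\lambda-\tau$ at distance at least $\delta h^3$ from the spectrum. Put
$$G=\tau(H-\lambda')^{-1}=G_0+G_1,$$
where $G_0$ is the part on the eigenvalues in $[\lambda-1,\lambda+1]$. Then
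$$\|G_0\|\le2h^{-3},\qquad\|G_1\|\lesssim\delta,\qquad\|G_0u-u\|_2\lesssim\delta h^{-3}.$$
By elliptic regularity, $G_0$ has a real symmetric kernel with $C^1$ norm at most $h^{-A_1}$.

Partition $M$ into $D\le h^{-A_2}$ cells of diameter at most $h^{A_1+2}$. Choose a point $x_j$ in each, and let $u_j$ be the integral of $u$ over that cell. Put
$$\mathcal S=\{j:\ \max_i|G_0(x_i,x_j)|\ge h^2\}.$$
For $j\notin\mathcal S$ we have $\|G_0(\cdot,x_j)\|_\infty\le2h^2$. Also $\sum|u_j|\lesssim1$. Hence, whenever $|b_j-u_j|\le h^{A_1+2}/D$ for all $j$,
$$\psi_0=\sum_{j\in\mathcal S}b_jG_0(\cdot,x_j)\quad\text{satisfies}\quad\|\psi_0-u\|_2\lesssim h^2.$$
By symmetry of the kernel, each $i\in\mathcal S$ has a partner $j$ {\em in} $\mathcal S$ with $|G_0(x_i,x_j)|\ge h^2$. If the $b_j$ are independent and uniform in their intervals, then $|\psi_0(x_i)|\le h^{A_1+4}/(2D^2)$ has probability at most $1/(2D)$. So we can choose them with $|\psi_0(x_i)|\ge h^{A_3}$ for all $i\in\mathcal S$.

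Replace the point masses in $\sum_{\mathcal S}b_j\delta_{x_j}$ by smooth bumps of mass $1$ and radius $h^{A_1+A_3+1}$. Call the result $F$, and let $\psi=GF$. Since $G_1$ commutes with $H$, we have $\|G_1F\|_{C^n}\le\delta h^{-A_4}$. For large $N$ it follows that $\|\psi-u\|_2\lesssim h^2$, and that $|\psi|\ge\frac12h^{A_3}$ on the support of $F$. Now $(H-\lambda')\psi=\tau F$, which says that
$$-\Delta_g\psi=\lambda'\varrho'\psi,\qquad\varrho'=\varrho\Big(1+\frac{\tau F}{\lambda'\psi}\Big).$$
Here $\varrho'$ is smooth, and $\|\varrho'-\varrho\|_{C^n}\le\delta h^{-A_5}\le h^2$ if $N$ is large.

It remains to make $\lambda'$ simple. Let $\varphi\geq0$ be a bump function in a ball where $\psi$ does not vanish. For small $\varepsilon$, replace $\psi$ by $\psi_\varepsilon=\psi+\varepsilon\varphi$, and on that ball replace $\varrho'$ by $\varrho_\varepsilon=-\Delta_g\psi_\varepsilon/(\lambda'\psi_\varepsilon)$. Then $\psi_\varepsilon$ is still an eigenfunction with eigenvalue $\lambda'$. For real $\phi$ in the $\lambda'$-eigenspace of $\varrho'g$, integration by parts gives
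$$\int\partial_\varepsilon\varrho_\varepsilon\big|_{\varepsilon=0}\,\phi^2\,dVol_g=-\frac1{\lambda'}\int\varphi\,(\Delta_g+\lambda'\varrho')\frac{\phi^2}\psi=-\frac2{\lambda'}\int\varphi\,\psi\,\Big|\nabla\frac\phi\psi\Big|^2.$$
This form is semidefinite, and by unique continuation its kernel is $\mathbb R\psi$. So all the other eigenvalue branches leave $\lambda'$ with nonzero speed, and a sufficiently small $\varepsilon\neq0$ will do. $\Box$

\section{Proof of Theorems~\ref{main} and \ref{generic}}\label{proofs}

Fix a primitive free homotopy class. Each negatively curved $C^2$ metric $g$ has a unique closed geodesic $\gamma_g$ in this class, and both $\gamma_g$ and $\Theta(g)$ depend continuously on $g$. Let $\mathcal O_j$ be the set of those $g$ having a simple eigenvalue greater than $j$ whose normalized eigenfunction satisfies
$$\int_{d(x,\gamma_g)<1/j}|\psi|^2\,dVol_g>\Theta(g)-\frac1j.$$
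Simple eigenvalues and their eigenfunctions vary continuously with the Dirichlet form and the volume. So $\mathcal O_j$ is open.

We claim that every smooth negatively curved $g$ is a $C^2$ limit of smooth conformal metrics in $\mathcal O_j$. Moreover, the perturbation can be taken arbitrarily small in $C^j$ outside any prescribed neighborhood of $\gamma_g$.

To see this, apply Proposition~\ref{quasimode} with $\eta$ small, $N$ large, and $U$ the $\frac1{2j}$-neighborhood of $\gamma_g$. For large $m$,
$$\int_U|u|^2-\Big(\Theta(g)-\frac1{2j}\Big)\|u\|_2^2\ge\frac1{4j}\|u\|_2^2.$$
The real or the imaginary part of $u$ accounts for at least half of the left side. That part has norm $\gtrsim_j1$, and a proportion at least $\Theta(g)-\frac1{2j}$ of its mass lies in $U$. Normalize it, and apply Lemma~\ref{eigenfunction} with $\varrho=1+V$ and $n=j+2$. The resulting metric is $O(\eta)$-close to $g$ in $C^2$. For small $\eta$ it is negatively curved, and its closed geodesic and its constant $\Theta$ are close to those of $g$. It therefore lies in $\mathcal O_j$, which proves the claim.

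\medskip
{\em Proof of Theorem~\ref{generic}:} Smooth metrics are $C^2$-dense, so each $\mathcal O_j$ is open and dense. Intersect these sets over $j$ and over the countably many classes, and apply Baire's theorem. If $g\in\bigcap_j\mathcal O_j$, with eigenfunctions $\psi_j$, then any weak-* limit point of $|\psi_j|^2dVol_g$ gives mass at least $\Theta(g)$ to every closed neighborhood of $\gamma_g$, and hence to $\gamma_g$. $\Box$

\medskip
{\em Proof of Theorem~\ref{main}:} Start from a closed $C^2$-ball $\mathcal B_0$ about $g_0$, of radius less than $\epsilon$, on which the curvature is negative, $|K+1|\le\epsilon$, and $\Theta\ge\frac12-\epsilon$. Using the claim, choose inductively smooth metrics $g_j\in\mathcal O_j$, conformal to $g_0$ and in the interior of $\mathcal B_{j-1}$, so that $g_j-g_{j-1}$ has $C^j$ norm at most $2^{-j}$ outside the $\frac1j$-neighborhood of $\gamma_{g_{j-1}}$. At each step choose a closed ball $\mathcal B_j\subset\mathcal O_j\cap\mathcal B_{j-1}$ about $g_j$, of positive radius at most $2^{-j}$.

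The $g_j$ converge in $C^2$ to a metric $g\in\mathcal B_0\cap\bigcap_j\mathcal O_j$, conformal to $g_0$. Since $\gamma_{g_j}\to\gamma_g$, they converge in $C^\infty$ on compact subsets of $M\setminus\gamma_g$. As in the previous proof, the eigenfunctions $\psi_j$ put mass at least $\Theta(g)\ge\frac12-\epsilon$ on $\gamma_g$ in the limit. $\Box$

\end{document}
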